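\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newcommand{\lead}[1]{\par\smallskip\noindent\leavevmode#1\par\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spanop}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[Complete and minimal exponentials]{Every bounded set on the line has a complete and minimal system of exponentials}
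\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every bounded measurable set $S\subset\R$ of positive
measure there is a complete and minimal system of exponentials with real
frequencies in $L^2(S)$. This answers a question of Olevskii for all
bounded sets. The proof combines an increasing chain of periodic
subspaces with a perturbation of the integers that imposes a single
prescribed linear condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R$ be a measurable set of finite positive measure, and put
\[
 e(x)=e^{2\pi ix},\qquad e_\lambda(x)=e(\lambda x).
\]
The system $\{e_\lambda\}_{\lambda\in\Lambda}$ is \emph{complete} in
$L^2(S)$ if its span is dense, and \emph{minimal} if each member lies at
positive distance from the span of the others. In a 2021 lecture,
Olevskii \cite[Section~6]{OlevskiiFields} asked whether one can always
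choose $\Lambda\subset\R$ with both properties.

A Riesz basis is complete and minimal. The answer is therefore positive
for finite unions of intervals, by Kozma and Nitzan \cite{KN}, for bounded
sets that multi-tile with a lattice \cite{GL14,Kolountzakis}, and for the
bounded remainder sets of Grepstad and Lev \cite{GL18}. This approach
cannot cover all sets: Kozma, Nitzan and Olevskii \cite{KNO} found a
bounded subset of the line with no Riesz basis of exponentials. Every set
of finite measure has an exponential frame, by Nitzan, Olevskii and
Ulanovskii \cite{NOU}, but a frame is minimal only if it is a Riesz basis.

Recently Ortega-Cerdà \cite{OC} and Wan \cite{Wan} showed that balls and
triangles have no exponential Riesz bases. In \cite{OC} it is also proved
that every bounded convex domain has a complete and minimal exponential
system. That construction rests on convexity and on division of entire
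functions, and the question on the line is left open there.

We answer it for all bounded sets.

\begin{theorem}\label{thm:main}
Let $S\subset\R$ be bounded and measurable, with positive measure. There
is a locally finite set $\Lambda\subset\R$ such that
$\{e_\lambda\}_{\lambda\in\Lambda}$ is complete and minimal in $L^2(S)$.
\end{theorem}

No regularity is assumed. The theorem applies to the set of \cite{KNO}
and to every Cantor set of positive measure. Olevskii's formulation also
allows unbounded sets of finite measure, and we do not settle that case.

We work with the Paley--Wiener space
\[
 PW_S=\Bigl\{F(\lambda)=\int_Sf(x)e(x\lambda)\,dx: f\in L^2(S)\Bigr\}
 \subset L^2(\R).
\]
Completeness means that no nonzero $F\in PW_S$ vanishes on $\Lambda$.
Minimality means that for each $\lambda\in\Lambda$ some $F\in PW_S$
vanishes on $\Lambda\setminus\{\lambda\}$ but not at $\lambda$. As in
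\cite{OC}, we add frequencies in finite batches. Each batch must improve
the approximation of a given function, while its span stays almost
orthogonal to that of the earlier batches.

The argument has four parts. First, a trace estimate gives periodic sets
of any subcritical density whose span is almost orthogonal to finitely
many given functions. Second, if $S$ is not a finite union of intervals,
we build an increasing chain of periodic subspaces of $PW_S$. Each has a
progression on which its sample values satisfy linear relations.
Orthogonality will be measured in the closed union of this chain. Third,
we perturb half of such a progression. In the limit, vanishing on the
perturbed points amounts to vanishing on the progression together with
one more condition, $\sum a_nF'(n)=0$, where the real numbers $a_n$ are
arbitrary. Finally, we choose the $a_n$ so that this condition removes a
fixed proportion of a given function.

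Several ingredients have precedents. Landau \cite{Landau} discovered that
small perturbations of the integers can greatly enlarge the span on a
disconnected set. Olevskii and Ulanovskii developed this phenomenon and
used periodization to construct uniqueness sets; see \cite{OU}. The
Vandermonde count in Section~\ref{sec:step} is the device behind
\cite{KN}. The theorem of Marcus, Spielman and Srivastava \cite{MSS} was
applied to exponential systems in \cite{NOU}, and the outer function in
Section~\ref{sec:condition} comes from Szeg\H o's prediction theory.

Sections~\ref{sec:periodic}--\ref{sec:choice} carry out the four parts in
order, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}.

\section{Periodic subspaces}\label{sec:periodic}

\lead{Periodization turns vanishing on a periodic set into linear algebra
in finite dimensions. We fix the notation and then find periodic sets
that hardly disturb a given finite-dimensional space.}

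From now on $S$ is bounded, and subspaces are closed. For a subspace
$H\subset PW_S$ and $A\subset\R$, put
\[
 H(A)=\{F\in H:F|_A=0\}.
\]
The reproducing kernels of $H$ are denoted by $k^H_\lambda$. Those with
$\lambda\in A$ span $H\ominus H(A)$. Subspaces \emph{converge} if their
orthogonal projections converge strongly. We write $V\subset_\varepsilon H$
if $\dist(v,H)\leq\varepsilon\|v\|$ for all $v\in V$.

\subsection{Fibers}

An \emph{$L$-periodic set} is a finite union of cosets of $L\Z$. A
subspace is \emph{$L$-periodic} if it is invariant under translation by
$\pm L$. For $t\in\R/L^{-1}\Z$, define the finite exponential sum
\[
 F_t(\lambda)=\sum_{x\in t+L^{-1}\Z}f(x)e(x\lambda),
\]
and give such sums the $\ell^2$ norm of their coefficients. Then
$\|F\|^2=\int\|F_t\|^2dt$ and
\begin{equation}\label{eq:fiber}
 F(\lambda+nL)=\int F_t(\lambda)e(nLt)\,dt\qquad(n\in\Z).
\end{equation}
By the range function theorem \cite{Helson}, an $L$-periodic subspace has
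the form $H=\{F:F_t\in H_t\text{ a.e.}\}$ for a measurable family of
spaces $H_t$, its \emph{fibers}. Its mean dimension is
\begin{equation}\label{eq:dimension}
 d(H)=\int\dim H_t\,dt=\frac1L\int_0^L\|k^H_\lambda\|^2\,d\lambda.
\end{equation}
If $Y$ is $L$-periodic, \eqref{eq:fiber} shows that the fibers of $H(Y)$
are $H_t(Y)$. In particular, if $H=PW_S(Y)$, the space $e(-t\lambda)H_t$
takes only finitely many values for $0\leq t<1/L$. We call these the
\emph{types} of $H$.

A fiber for the period $qL$ is the direct sum of $q$ fibers for the period
$L$, which are the eigenspaces of translation by $L$. We say that
\emph{most} fibers have a property if the proportion that have it tends
to one as $q\to\infty$. We use the following three facts.
\begin{enumerate}
\item Riemann sums of a bounded measurable function converge in measure
to its integral. Thus most fibers for the period $qL$ have dimension
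$(d(H)+o(1))qL$, and contain many summands from any given set of fibers
of positive measure.
\item If most fibers of a $qL$-periodic space $D_q$ are zero, then
$D_q\to0$. Indeed, the members of $D_q$ have their spectra in a subset of
$S$ whose measure tends to zero.
\item For a finite-dimensional space $E$ of entire functions, almost
every $y\in\R^m$ satisfies $\dim E(\{y_1,\dots,y_m\})=(\dim E-m)_+$.
\end{enumerate}

\subsection{Periodic sets with a hole}

\lead{A subcritical periodic set with a long gap spends almost all of its
trace outside the gap. We translate the gap to the origin.}

\begin{lemma}\label{lem:hole}
Let $H$ be $1$-periodic, let $V\subset H$ be finite-dimensional, and let
$0<\rho<d(H)$ and $\varepsilon>0$. There are arbitrarily large integers
$L$ such that, with $m=\lfloor\rho L\rfloor$,
\[
 V\subset_\varepsilon H(Y),\qquad Y=\{y_1,\dots,y_m\}+L\Z,
\]
for a non-null set of $y\in\R^m$.
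\end{lemma}

\begin{proof}
Write $\kappa_M(\lambda)=\|k^M_\lambda\|^2$. Fix $\rho<\rho_1<d(H)$ and
$\sigma>0$. For large $q$, a generic $q$-periodic set $Y_0$ with
$\lceil\rho_1q\rceil$ cosets has density $\rho_0\geq\rho_1$ and satisfies
\[
 d\bigl(H\ominus H(Y_0)\bigr)>\rho_0-\sigma.
\]
By monotone convergence, finitely many of the kernels $k^H_y$, $y\in Y_0$,
already span a space $M_0$ with $\int_0^q\kappa_{M_0}>q(\rho_0-\sigma)$.

Let $y_1,\dots,y_m$ be the first $m$ nonnegative points of $Y_0$, let
$M_1$ be the span of their kernels, and put
$L'=m/\rho_0\leq(\rho/\rho_1)L$. The space $M_1$ contains the translates
of $M_0$ by all but a bounded number of the multiples of $q$ in $[0,L']$.
For large $L$ it follows that
\[
 \int_0^{L'}\kappa_{M_1}\geq(\rho_0-\sigma)L'-O(1)>m-\sigma L.
\]
The integral is lower semicontinuous in $y$, so the strict inequality
holds on an open subset of $\R^m$.

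For such $y$, let $M=H\ominus H(Y)\supset M_1$. Its fibers have dimension
at most $m$, so $\int_0^L\kappa_M\leq m$ by \eqref{eq:dimension}. Hence
$\int_{L'}^L\kappa_M<\sigma L$. Given $R\geq1$, if $L$ is large there is
an integer $n$ with
\[
 \int_{n-R}^{n+R}\kappa_M\leq CR\sigma,
\]
where $C$ depends only on $\rho/\rho_1$. One value of $n$ serves for a
non-null set of $y$. Replacing $Y$ by $Y-n$, we may assume $n=0$. A unit
vector $F\in M$ satisfies $|F|^2\leq\kappa_M$, and so
\[
 |\langle v,F\rangle|\leq(CR\sigma)^{1/2}\|v\|+\|v\|_{L^2(|\lambda|>R)}
 \qquad(v\in V).
\]
Choose $R$ large and then $\sigma$ small.
\end{proof}

\begin{lemma}\label{lem:kill}
Let $D\subsetneq H$ be subspaces with a common period, let $V\subset H$
be finite-dimensional, and let $\varepsilon>0$. There is a periodic set
$Y$ such that
\[
 V\subset_\varepsilon H(Y)\ominus D(Y).
\]
\end{lemma}

\begin{proof}
Rescale the period to one and apply Lemma~\ref{lem:hole} with
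$d(D)<\rho<d(H)$ and with $\varepsilon/2$. Most fibers of $D$ for the
period $L$ have dimension less than $m$. For generic $y$, most fibers of
$D(Y)$ are therefore zero, and $D(Y)\to0$ as $L\to\infty$.
\end{proof}

\section{An increasing chain of periodic spaces}\label{sec:chain}

\lead{We remove cosets from a periodic zero set, so that every point
eventually ceases to be a common zero. The difficulty is to preserve
linear relations among the remaining samples. We obtain them from an
accumulation point of the boundary of $S$, adjusting the period slightly
at each step.}

Let $\partial$ be the compact set of points all of whose neighborhoods
meet both $S$ and its complement in positive measure. If $\partial$ is
finite, $S$ is a finite union of intervals up to a null set, and
Theorem~\ref{thm:main} follows from the existence of a Riesz basis
\cite{KN}. We assume from now on that $\partial$ is infinite.

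\begin{proposition}\label{prop:chain}
There are $L_i$-periodic sets $\Sigma_i\subset\Sigma_0$ and points
$b_i\in\Sigma_0$ such that the spaces
\[
 G_i=PW_S(\Sigma_i),\qquad H_i=G_i(b_i+L_i\Z)
\]
have the following properties for $i\geq1$.
\begin{enumerate}
\item[(a)] $G_{i-1}\subset H_i\subset G_i$, and no point of $\Sigma_0$ is
a common zero of all the spaces $G_i$.
\item[(b)] The set $B_i=\{t:(G_i)_t=(H_i)_t\}$ is neither null nor conull.
\item[(c)] Let $B_i'$ be the set of $t$ such that $F'(b_i)=0$ for all
$F\in(H_i)_t$. For large $i$, either $B_i'$ is null, or $B_i\cup B_i'$
has relative measure at most $1/20$.
\end{enumerate}
\end{proposition}

Change $S$ on a null set so that $\one_S$ is locally constant off
$\partial$, and so that $S$ is open if $|S\cap\partial|=0$. We distinguish
three cases and choose a set $K\subset\partial$ in each.
\begin{enumerate}
\item[(I)] $|\partial|>0$. Take $K=S\cap\partial$ if this set has
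positive measure, and $K=\partial$ otherwise.
\item[(II)] $\partial$ is countable. Take $K=\{x_*\}$, where $x_*$ is an
isolated point of the derived set of $\partial$.
\item[(III)] $\partial$ is null and uncountable. Take a nonempty perfect
set $K\subset\partial$.
\end{enumerate}

\subsection{Patterns}

The \emph{pattern} of $x$ at step $s>0$ is the finite set
\[
 X(x,s)=\{l\in\Z:x+ls\in S\}.
\]
A pattern \emph{occurs} at $s$ if it equals $X(x,s)$ for a set of $x$ of
positive measure. More generally, consider conditions $x+ls\in S_l$ for
all $l\in\Z$, where the $S_l$ are measurable and $S_l=\R\setminus S$ for
large $|l|$. We say that they occur at $s$ if they hold for a set of $x$
of positive measure.

\begin{lemma}\label{lem:flip}
The set of steps at which given conditions occur is open. Suppose they
occur at $s_0$, and $S_j\subset\partial$ for some $j$. After replacing
$S_j$ by either $S$ or $\R\setminus S$, they occur at steps arbitrarily
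close to $s_0$.
\end{lemma}

\begin{proof}
The first assertion follows from continuity of translation in
$L^1_{\rm loc}$. For the same reason, if $I$ is a small interval about
$s_0$, the function
\[
 y\longmapsto\bigl|\{s\in I:y+(l-j)s\in S_l\text{ for all }l\neq j\}\bigr|
\]
is continuous. By Fubini's theorem it is positive at a point of
$\partial$. It is therefore positive on subsets of positive measure of
both $S$ and $\R\setminus S$. Apply Fubini's theorem again.
\end{proof}

A finite set $\fa\subset\R/\Z$ and a step $s$ describe the periodic set
$s^{-1}(\fa+\Z)$. An \emph{$X$-sum} is a function
$\sum_{l\in X}c_le(l\alpha)$ on $\R/\Z$. With $\alpha=s\lambda$, the fiber
of $PW_S$ at $x$, for the period $1/s$, consists of the $X(x,s)$-sums
multiplied by $e(x\lambda)$. The restrictions of the $X$-sums to $\fa$ form
the space
\[
 R_\fa(X)=\spanop\{\xi_l:l\in X\}\subset\C^\fa,\qquad
 \xi_l=(e(l\alpha))_{\alpha\in\fa}.
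\]
A \emph{relation} for $X$ is a vector $c\in\C^\fa$ with $c\cdot\xi_l=0$
for all $l\in X$. A point $b$ is \emph{free over $\fa$ on $X$} if some
$X$-sum vanishes on $\fa$ but not at $b$.

Let $X\subset\Z\setminus\{0\}$ be finite and put $X^+=X\cup\{0\}$. Let $I$
be an open interval of steps. We call $(\fa,X,I)$ \emph{active} if:
\begin{itemize}
\item $\xi_0\notin R_\fa(X)$, and both $X$ and $X^+$ occur at every
$s\in I$;
\item in case (I), for each $s\in I$ we have $X(x,s)\setminus\{0\}=X$ on
a subset of $K$ of positive measure;
\item in cases (II) and (III), there is $x\in K$ such that, for all
$s\in I$, we have $X(x,s)\setminus\{0\}=X$ and $x+ls\notin\partial$ for
$l\neq0$.
\end{itemize}
Shrinking $I$ preserves these conditions. An active triple is
\emph{reduced} if the relations for $X$ are the multiples of one vector
with no zero coordinate. Then $R_\fa(X^+)=\C^\fa$, and each $b\in\fa$ is
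free over $\fa\setminus\{b\}$ on $X^+$ but not on $X$.

Every active triple can be reduced by shrinking $\fa$. Indeed, take a
relation $c$ of minimal support subject to $c\cdot\xi_0\neq0$. If its
support carried a second independent relation, it would carry a nonzero
relation annihilating $\xi_0$. Subtracting a multiple of that relation
would shrink the support of $c$.

\subsection{Freeing one point}\label{sec:step}

For $q\geq2$ put $\fa^q=\{\alpha\in\R/\Z:q\alpha\in\fa\}$. At step $s/q$
this describes the same periodic set as $\fa$ does at step $s$.

\begin{lemma}\label{lem:step}
Let $(\fa,X,I)$ be reduced, and let $b\in\R$ represent a point of $\fa$.
There are $q\geq2$, an active triple $(\fa_1,X_1,I_1)$ with
$\fa_1\subset\fa^q$ and $I_1\subset I/q$, and a pattern $W$ occurring
throughout $I_1$, such that $b/q$ is free over $\fa_1$ on $W$ but not on
$X_1^+$. If $|S\cap\partial|>0$, we can also arrange that $b/q$ is free
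over $\fa_1$ on at least $39/40$ of the fibers, at every step in $I_1$.
\end{lemma}

We begin with observations common to the three cases. A pattern $X_1$
splits into $q$ \emph{subpatterns} $\{j:r+qj\in X_1\}$, $0\leq r<q$. The
one with $r=0$ is called central. Translation by $1/q$ acts on
$\C^{\fa^q}$, and each of its eigenspaces is a copy of $\C^\fa$. Up to
diagonal factors, $R_{\fa^q}(X_1)$ is the direct sum of the spaces $R_\fa$
of the subpatterns. We shall choose $X_1$ with central subpattern $X$, and
arrange that
\begin{equation}\label{eq:determine}
 \text{every $X_1^+$-sum vanishing on $\fa_1$ vanishes on $\fa^q$.}
\end{equation}
Then $b/q$ is not free on $X_1^+$. Moreover, the central part of such a
sum vanishes on $\fa^q$, so its constant term is zero. This says that
$\xi_0\notin R_{\fa_1}(X_1)$.

For a pattern $W$, let $\nu(W)$ count the subpatterns on which $b$ is free
over $\fa\setminus\{b\}$. Consider the $W$-sums vanishing on
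$(\fa\setminus\{b\})^q$. Their values at the points $(b+n)/q$ are the
linear combinations of $\nu(W)$ distinct geometric sequences in $n$. For
$k<q$ take
\[
 \fa_1=(\fa\setminus\{b\})^q\cup\{(b-1)/q,\dots,(b-k)/q\}.
\]
By Vandermonde's determinant, $b/q$ is free over $\fa_1$ on $W$ exactly
when $\nu(W)>k$, and \eqref{eq:determine} holds if $k=\nu(X_1^+)$. In
cases (I) and (II) we therefore look for patterns with
\begin{equation}\label{eq:higher}
 \nu(W)>\nu(X_1^+).
\end{equation}

\subsection{Boundary of positive measure}

\begin{proof}[Proof of Lemma~\ref{lem:step} in case (I)]
Call $x$ \emph{marked} at step $s$ if $x\in K$ and
$X(x,s)\setminus\{0\}=X$. Fix $s_0\in I$. For large $q$, more than $39/40$
of the progressions of step $s_0/q$ contain two marked points lying in
different subprogressions of step $s_0$. By continuity of translation,
this persists for $s$ in an interval $I_0\subset I$.

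Among the doubly marked patterns that occur at some step in $I_0/q$,
choose one with the least value of $\nu$. Place its marks at indices $0$
and $j$. By repeated use of Lemma~\ref{lem:flip}, there is an interval
$I_1\subset I_0/q$ on which this pattern occurs together with the three
patterns obtained by switching membership in $S$ at one or both marks.
When only $j$ is switched, the point of index $0$ remains in $K$.

Let $X_1$ be the pattern that omits both marks and $W$ the one that
contains both. Then $\nu(W)=\nu(X_1^+)+1$, and the resulting triple is
active. If $K\subset S$, then $W$ is the minimizing pattern. In that case
every doubly marked progression has $\nu>\nu(X_1^+)$, which gives the
last assertion of the lemma.
\end{proof}

\subsection{Countable boundary}

\lead{Here the count $\nu$ is a Riemann sum of a fixed function. If it
were always largest at $x_*$, the Fourier transform of that function
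would be too small to account for infinitely many jumps.}

\begin{proof}[Proof of Lemma~\ref{lem:step} in case (II)]
Translate so that $x_*=0$. The steps $s$ for which some progression
$x+s\Z$ contains two points of $\partial$ form a closed countable subset
of $(0,\infty)$. Shrink $I$ to avoid it.

Let $\psi(x,s)$ be $1$ if $b$ is free over $\fa\setminus\{b\}$ on
$X(x,s)$, and $0$ otherwise. Near each $y\in\partial$, the function
$\psi(\cdot,s)$ is either constant or equal to $\one_S$. Which of these
holds is independent of $s\in I$ and locally constant in $y$, and the
second holds at $y=0$. Choose a smooth function $\omega$ equal to $0$ near
points of the first kind and to $1$ near points of the second. The
distribution $\mu=\omega\,(\one_S)'$ is supported on $\partial$, and
\[
 \partial_x\psi(x,s)=\sum_l\mu(x+ls).
\]
Since $\psi$ is periodic in $x$, the integral of $\mu$ is zero. Thus
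$\mu=\chi'$ for a bounded function $\chi$ with compact support. Near $0$
it equals $c_0+\one_S$, and we define $\chi(0)=c_0+1$.

Every large $P$ has the form $q/s$ with $s\in I$. Up to a constant
independent of $x$, the count $\nu(X(x,1/P))$ equals
\[
 \Delta_P(x)=\sum_l\chi(x+l/P)-P\int\chi
\]
almost everywhere. For almost every $P$, no point $l/P$ with $l\neq0$
lies in $\partial$. If for one such large $P$ we have
$\Delta_P>\Delta_P(0)$ on a set of positive measure, then
\eqref{eq:higher} holds for $X_1=X(0,1/P)\setminus\{0\}$ and some pattern
$W$ occurring at $1/P$. A small interval $I_1$ about $1/P$ completes the
proof.

Suppose instead that $\Delta_P\leq\Delta_P(0)$ almost everywhere, for
almost every large $P$. The periodic function $\Delta_P$ has mean zero,
and its first Fourier coefficient is $\widehat\mu(P)/2\pi i$, where
$\widehat\mu(P)=\langle\mu,e(-Px)\rangle$. Hence
$|\widehat\mu(P)|\leq4\pi\Delta_P(0)$. Fix a smooth probability density
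$w$ supported in $[1,2]$, and write
$\langle g\rangle_Q=\int g(Qr)w(r)\,dr$. With $w_1(r)=rw(r)$, a change of
variables gives
\[
 \langle\Delta_P(0)\rangle_Q=\chi(0)+Q\int\chi(y)
 \Bigl[\frac1{Q|y|}\sum_{l\geq1}w_1\Bigl(\frac l{Q|y|}\Bigr)
       -\int w_1\Bigr]dy.
\]
The bracket is $O(\min\{1,(Qy)^{-2}\})$. Therefore
\begin{equation}\label{eq:bounded-mean}
 \langle|\widehat\mu|\rangle_Q\leq C\qquad\text{for all large }Q.
\end{equation}

If $y$ is not an accumulation point of $\partial$, then $\mu$ equals
$\mu\{y\}\delta_y$ near $y$, with $\mu\{y\}\in\{0,\pm1\}$, and
$\langle\widehat\mu(P)e(Py)\rangle_Q\to\mu\{y\}$. Given $N$, choose
$d_1,\dots,d_N\in\partial\setminus\{0\}$ near $0$, all with the same pair
$(\mu\{d_j\},\mu\{-d_j\})$. The first entry of this pair is $\pm1$. The
points $\pm d_j$ are not accumulation points of $\partial$. So if $|d_j|$
decreases fast enough, no signed sum of two or more distinct $d_j$ lies
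in $\partial$. The product
\[
 \Psi(P)=\prod_{j=1}^N\Bigl(1+\frac i{\sqrt N}\cos(2\pi Pd_j+\pi/4)\Bigr)
\]
satisfies $|\Psi|\leq2$. On expanding it we find that
\[
 \lim_{Q\to\infty}\bigl|\langle\widehat\mu\,(\Psi-1)\rangle_Q\bigr|
 =\frac{\sqrt N}2\bigl|e^{i\pi/4}\mu\{d_1\}+e^{-i\pi/4}\mu\{-d_1\}\bigr|
 \geq\frac{\sqrt N}2.
\]
For large $N$ this contradicts \eqref{eq:bounded-mean}.
\end{proof}

\subsection{Uncountable boundary of measure zero}

\lead{Several points of a progression may now cross the boundary at once.
We use the perfect set $K$ to isolate a single crossing.}

Let $\xi_l$ be vectors indexed by a finite set of nonzero integers. Call
$(x,s)$ \emph{regular} if none of the corresponding points $x+ls$ lies in
$\partial$. At regular points put
\[
 R(x,s)=\spanop\{\xi_l:x+ls\in S\}.
\]
This function is locally constant. A \emph{box} is the product of a
nonempty relatively open subset of $K$ and an open interval.

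\begin{lemma}\label{lem:crossing}
In case (III), suppose that within a box $R(x,\cdot)$ is nonconstant for
some $x$. Then the box contains regular points $(x,s)$ and $(x',s)$ such
that, for some $l$,
\[
 \xi_l\notin R(x,s),\qquad R(x',s)=R(x,s)+\C\xi_l.
\]
\end{lemma}

\begin{proof}
Put $\Pi_l=\{(x,s):x+ls\in\partial\}$. If $\Pi_l$ meets a box, it cannot
coincide there with $\Pi_j$ for $j\neq l$. Otherwise, comparing two nearby
points $x,x+h\in K$ would show that $\partial$ is locally invariant under
translation by $h(1-l/j)$, with $h\neq0$ arbitrarily small. The closed set
$\partial$ would then contain an interval.

We show by induction on the number of indices that some smaller box meets
a set $\Pi_l$ and satisfies
\begin{equation}\label{eq:single}
 R(x,s)=R_0+\one_S(x+ls)\C\xi_l,\qquad \xi_l\notin R_0,
\end{equation}
with $R_0$ fixed. First shrink the box so that $R(x,\cdot)$ is nonconstant
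for every $x$. Only countably many $x$ admit a step $s$ at which two of
the points $x+ls$ are endpoints of components of $\R\setminus\partial$.
Avoiding those $x$, choose a regular point $(x,s_1)$ at which
$R_1=R(x,s_1)$ has the least dimension in the box.

The points $x+ls_1$ with $\xi_l\notin R_1$ lie outside $S\cup\partial$.
Vary $s$. Until one of these points meets $\partial$, we have
$R(x,s)\subset R_1$, and hence $R(x,s)=R_1$. So in one of the two
directions a first meeting takes place, at a step $s_0$ within the box.
By the choice of $x$ it involves a single index $l$. On a small box about
$(x,s_0)$,
\[
 R(x,s)=R'(x,s)+\one_S(x+ls)\C\xi_l,
\]
where $R'$ is formed from the vectors lying in $R_1$. If $R'$ does not
depend on $s$ there, it is constant near $(x,s_0)$, and \eqref{eq:single}
follows. Otherwise the induction hypothesis gives a smaller box on which
$R'$ has the form \eqref{eq:single} with an index $j\neq l$. That box
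contains a point of exactly one of $\Pi_l$ and $\Pi_j$. Near this point
$R$ has the form \eqref{eq:single}.

Finally, take $(x,s_0)\in\Pi_l$ in a box where \eqref{eq:single} holds.
The function $\one_S$ is not almost everywhere constant near $x+ls_0$, so
it does not have arbitrarily small local periods there. Hence for some
$x'\in K$ near $x$ we have $\one_S(x+ls)\neq\one_S(x'+ls)$ on a set of
steps of positive measure. Choose such a step with both points regular,
and interchange $x$ and $x'$ if necessary.
\end{proof}

We also need a standard fact about vector configurations
\cite[Chapter~4]{Oxley}. A finite family of vectors is \emph{connected} if
it cannot be split into two nonempty subfamilies with independent spans.
Every family splits uniquely into connected components with independent
spans. Any two members of a connected family belong to a common minimal
dependent subfamily.

\begin{proof}[Proof of Lemma~\ref{lem:step} in case (III)]
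Let $x\in K$ be as in the definition of an active triple. After shrinking
$I$, there is a short interval $O$ about $x$ with
$X(y,s)\setminus\{0\}=X$ for $y\in O$ and $s\in I$. It contains an
interval outside $S$, and a point $y_1\in\partial$ other than $x$.

Let $q$ be a large prime. Every progression with step in $I/q$ meets
$O\setminus S$, so one of its subpatterns is a translate of $X$. Also
$x+ls=y_1$ for some $s\in I/q$ and some $l$ not divisible by $q$. As $s$
passes this value, a noncentral subpattern changes between translates of
$X$ and $X^+$. Thus $R_{\fa^q}(X(x,s)\cup\{0\})$ is nonconstant in $s$.

Apply Lemma~\ref{lem:crossing} modulo $\xi_0$ on the box
$(K\cap O)\times I/q$. We obtain patterns $X_1^+$ and $W$, arising at
regular points of this box with the same step, such that
\[
 R:=R_{\fa^q}(X_1^+),\qquad R_{\fa^q}(W)=R+\C\xi_l,\qquad\xi_l\notin R.
\]
Let $I_1$ be a small interval about that step. It remains to choose
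$\fa_1$.

We claim that the images of the coordinate vectors $\delta_\alpha$ in
$\C^{\fa^q}/R$ form a connected family. Translation by $1/q$ permutes the
components. Suppose one component is not invariant. Since $q$ is prime,
it has $q$ distinct translates, and their spans are independent. The
quotient contains no nonzero invariant vector, because the central
subpattern satisfies $R_\fa(X^+)=\C^\fa$. So the span of that component is
zero, and $R$ contains a coordinate vector. Projecting onto an eigenspace
with subpattern $X$ puts a coordinate vector in $R_\fa(X)$, which is
impossible for a reduced triple. Therefore all components are invariant.
They induce a splitting of the hyperplane $R_\fa(X)$ along a partition of
$\fa$. The equation of this hyperplane involves every coordinate, so
there is only one component.

Adjoining the nonzero image of $\xi_l$ keeps the family connected. Take a
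minimal dependent subfamily consisting of $\xi_l$ and vectors
$\delta_\alpha$, $\alpha\in\mathfrak d$, with $b/q\in\mathfrak d$. Put
$\fa_1=\fa^q\setminus\mathfrak d$. These $\delta_\alpha$ are independent
modulo $R$, which is \eqref{eq:determine}. The dependence gives a vector
in $R+\C\xi_l$ with support exactly $\mathfrak d$. Thus $b/q$ is free over
$\fa_1$ on $W$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
The triple $(\{0\},\emptyset,I)$ is reduced if all steps in $I$ exceed
$\diam S$. Apply Lemma~\ref{lem:step} to it. Here each subpattern has at
most one element, so both $\nu$ and $\dim R_{\fa^q}$ equal the cardinality
of the pattern. In each of the three cases we obtain $X_1$, $I_1$ and a
pattern $W_0$ with $|W_0|>|X_1^+|$.

Choose a generic set $\fa_0\subset\R/\Z$ of $|X_1^+|$ points. The vectors
$\xi_l$, $l\in X_1^+$, are then independent, so $(\fa_0,X_1,I_1)$ is
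active. Since $|W_0|>|\fa_0|$, for each $\alpha\in\fa_0$ the evaluations
on $\fa_0$ and the derivative at $\alpha$ are independent on $W_0$-sums.
Thus
\begin{equation}\label{eq:simple}
 \text{some $W_0$-sum vanishes on $\fa_0$ and has a simple zero at $\alpha$.}
\end{equation}

Start from this triple and enumerate the points of $\fa_0+\Z$. We treat
them in turn, dividing them by $q$ whenever the step is divided by $q$.
Reduce the current triple to $(\fa,X,I)$, and let $b$ be the next point.
If $b$ is free over $\fa$ on a pattern occurring at some step in $I$,
shrink $I$ so that this pattern occurs throughout, and pass to the next
point.

Otherwise, adjoining $b$ to $\fa$ imposes no new condition on $PW_S$, at
any step in $I$. We claim that $\fa\cup\{b\}$ has a subset containing $b$
that gives a reduced triple. Assume $b\notin\fa$. As $b$ is not free on
$X^+$, there is a relation $c'$ for $X^+$ on $\fa\cup\{b\}$ with
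$c'_b\neq0$. It has another nonzero coordinate $c'_\alpha$. The relations
for $X$ on $\fa\cup\{b\}$ are spanned by $c'$ and the old relation $c$.
The support of $c-(c_\alpha/c'_\alpha)c'$ is the required subset. Apply
Lemma~\ref{lem:step} to this reduced triple and to $b$, and continue with
the resulting triple.

The second alternative occurs infinitely often, since the points of a
fixed $\fa$ are never free over it. Choose the intervals so that, in the
original scale, each contains the closure of the next, and fix a step $s$
in their intersection. Put $\Sigma_0=s^{-1}(\fa_0+\Z)$ and $L_0=1/s$. The
$i$th subsequent application of Lemma~\ref{lem:step} gives a periodic set
$\Sigma_i\subset\Sigma_0$, a period $L_i$ that is a proper multiple of
$L_{i-1}$, and a point $b_i\in\Sigma_0$. Properties (a) and (b) follow
from the construction and the lemma.

By \eqref{eq:simple}, a fiber lies outside $B_i'$ as soon as one of its
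summands for the period $L_0$ has a pattern containing a translate of
$W_0$. These summands form a set of positive measure, so the relative
measure of $B_i'$ tends to zero. If $S$ is open they form an open set, and
$B_i'$ is empty for large $i$. If not, $|S\cap\partial|>0$ and $B_i$ has
relative measure at most $1/40$. This proves (c).
\end{proof}

\section{Imposing one linear condition}\label{sec:condition}

\lead{We perturb half of a progression so that its Gram matrix becomes
comparable to a Toeplitz matrix whose symbol is tiny on the relation set.
Near the end of the half-line, all coefficients are then governed by one
linear functional. A further small displacement of finitely many points
adds exactly one vector to the limiting span.}

Fix a large $i$ and omit it from the notation. An affine change of
$\lambda$, which dilates $S$, turns $b_i+L_i\Z$ into $\Z$. Thus $G$ is
$1$-periodic and $H=G(\Z)$. Let $k_\lambda,k'_\lambda\in G$ represent
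$F(\lambda)$ and $F'(\lambda)$, and let $P_H$ be the projection onto $H$.

\begin{proposition}\label{prop:condition}
There are an integer $p\geq1$ and a unimodular number $\theta$ with the
following property. For every finitely supported real sequence $(a_j)$,
the space
\[
 \Bigl\{F\in H:\sum_ja_j\bar\theta^{\,j}F'(pj)=0\Bigr\}
\]
is a limit of spaces $G(\Gamma)$ with $\Gamma\subset\R$.
\end{proposition}

\subsection{A Toeplitz estimate}

For $c\in\ell^2(\Z)$ write $\widehat c(t)=\sum c_ne(-nt)$.

\begin{lemma}\label{lem:toeplitz}
There are $r_n\in\{0,1\}$ such that the operators
$T_\eta c=\sum c_nk_{n+\eta r_n}$ satisfy
\begin{equation}\label{eq:toeplitz}
 \|T_\eta c\|^2\asymp\int_{B^c}|\widehat c|^2+\eta^2\int_B|\widehat c|^2,
\end{equation}
uniformly for small $\eta>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:fiber},
\[
 \Bigl\|\sum c_nk_n\Bigr\|^2=\int|\widehat c|^2w,\qquad
 \Bigl\|P_H\sum c_nk_n'\Bigr\|^2=\int|\widehat c|^2w_1.
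\]
Here $w(t)$ is the squared norm of $F\mapsto F(0)$ on $G_t$, and $w_1(t)$
is that of $F\mapsto F'(0)$ on $H_t$. There are finitely many types, so
$w\asymp1-\one_B$ and $w_1\asymp1-\one_{B'}$.

We first find $r_n$ such that $T'c=\sum r_nc_nk_n'$ satisfies
\begin{equation}\label{eq:regularize}
 \|P_HT'c\|\gtrsim\|c\|\qquad\text{if $\widehat c$ is supported in $B$.}
\end{equation}
If $B'$ is null, take $r_n=1$. Otherwise $E=B\cup B'$ has measure at most
$1/20$. By \cite[Corollary~1.5]{MSS}, finitely many vectors $v_n$ with
$\sum v_nv_n^*=I$ and $\|v_n\|^2\leq\delta$ can be split into two groups,
each satisfying $\|\sum v_nv_n^*\|\leq(2^{-1/2}+\delta^{1/2})^2$. By
adjoining short vectors and using a diagonal argument, the same holds for
countable families with $\sum v_nv_n^*\leq I$. Apply this to the functions
$e(nt)$ in $L^2(E)$, for which the bound is less than $9/10$. Let $r$ be
the indicator of one group. If $\widehat c$ is supported in $E$, then
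\[
 \|rc\|^2\geq\tfrac1{10}\|c\|^2,\qquad
 \int_{E^c}|\widehat{rc}|^2\geq\tfrac1{10}\|rc\|^2,
\]
and \eqref{eq:regularize} follows.

Taylor's formula and the Plancherel--P\'olya inequality give
\begin{equation}\label{eq:taylor}
 T_\eta=T_0+\eta T'+O(\eta^2),\qquad P_HT_0=0,
\end{equation}
in operator norm. This proves the upper bound in \eqref{eq:toeplitz}. For
the lower bound, write $c=c_1+c_2$, with $\widehat c_1$ supported in $B^c$
and $\widehat c_2$ in $B$. Using \eqref{eq:taylor}, first directly and
then after applying $P_H$, we get
\[
 \|c_1\|\lesssim\|T_\eta c\|+\eta\|c\|,\qquad
 \eta\|c_2\|\lesssim\|T_\eta c\|+\eta\|c_1\|+\eta^2\|c\|.
\]
For small $\eta$ these imply $\|c_1\|+\eta\|c_2\|\lesssim\|T_\eta c\|$.
\end{proof}

\subsection{The end of a half-line}

\begin{proof}[Proof of Proposition~\ref{prop:condition}]
Let $g$ be holomorphic in the unit disk, with $g(0)=|B|$ and with real
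part the Poisson integral of $\one_B$ in the variable $z=e(-t)$. Since
$\one_B$ is not constant,
\[
 g(z)=|B|+g_pz^p+\cdots,\qquad g_p\neq0,
\]
for some $p\geq1$. Put $\theta=g_p/|g_p|$. After shifting the indices, we
must show that
\[
 M=(G\ominus H)+\C u,\qquad u=\sum_{j=0}^{j_0}a_j\theta^jk'_{pj-N},
\]
is a limit of closed spans of kernels, where $N$ is a multiple of $p$. We
may assume $P_Hu\neq0$, as otherwise $\Gamma=\Z$ will do.

Consider only sequences $c$ supported on $n\geq-N$. Put
$\ell=\log(1/\eta)$ and
\[
 h(z)=e^{-\ell g(z)}\sum_{n\geq0}c_{n-N}z^n.
\]
The factor $e^{-\ell g}$ has modulus $\eta$ on $B$ and $1$ on $B^c$. So
$c\mapsto h$ is a bijection onto the Hardy space of the disk, and
\eqref{eq:toeplitz} reads $\|T_\eta c\|\asymp\|h\|$.

Write $e^{\ell g}=\sum\gamma_nz^n$. Then $\gamma_n/\gamma_0$ is a
polynomial in $\ell$ of degree at most $n/p$, and
\[
 \gamma_0=\eta^{-|B|},\qquad
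 \gamma_{pj}=\gamma_0\frac{(\ell g_p)^j}{j!}\bigl(1+O(1/\ell)\bigr).
\]
In particular $\gamma_n=O(|\gamma_{pj}|/\ell)$ for $n<pj$. Multiplying $h$
by $e^{\ell g}$ gives
\begin{equation}\label{eq:rank-one}
 c_{pj-N}=|\gamma_{pj}|\,\theta^j\bigl(h(0)+O(\|h\|/\ell)\bigr),
 \qquad0\leq j\leq j_0.
\end{equation}

For $0\leq j\leq j_0$, move the point of index $pj-N$ by the additional
real amount $\sqrt\ell\,a_j/|\gamma_{pj}|$. This is $O(\eta^{|B|/2})$. Let
$\widetilde T_\eta$ be the synthesis operator of the resulting points with
indices $n\geq-N$, and let $M_\eta$ be the closure of its range. By
\eqref{eq:rank-one},
\begin{equation}\label{eq:perturbed}
 \widetilde T_\eta c=T_\eta c+\sqrt\ell\,h(0)\,u+o(\|h\|)
 \qquad(\eta\to0),
\end{equation}
uniformly in $c$. To prove that $M_\eta\to M$, it suffices to check two
things. Every vector of $M$ must be a limit of vectors of $M_\eta$, and
every weak limit of bounded vectors of $M_\eta$ must lie in $M$.

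Each $k_n$ with $n\geq-N$ is a limit of vectors of $M_\eta$. These kernels
span $G\ominus H$. Indeed, if $F\in G$ vanishes at all $n\geq-N$, then
$t\mapsto F_t(0)$ has one-sided spectrum and vanishes on $B$, so it is
zero. Taking $h=\ell^{-1/2}$ in \eqref{eq:perturbed} shows that $u$ is
such a limit too. This gives the first assertion.

For the second, let $h=h_\eta$ be bounded as $\eta\to0$. Then $\eta c$ is
bounded in $\ell^2$, and $\eta\widehat c\to0$ in $L^2(B^c)$. A weak limit
of $\eta\widehat c$ has one-sided spectrum and vanishes on $B^c$, so it is
zero. By \eqref{eq:taylor},
\begin{equation}\label{eq:weak}
 P_HT_\eta c\longrightarrow0\quad\text{weakly}.
\end{equation}
It follows that $\|h\|\lesssim\|\widetilde T_\eta c\|$ for small $\eta$.
Indeed, suppose $\|h\|=1$ and $\widetilde T_\eta c\to0$ along a sequence.
Applying $P_H$ to \eqref{eq:perturbed} gives $\sqrt\ell\,h(0)\to0$. Then
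$T_\eta c\to0$, contrary to $\|T_\eta c\|\asymp1$. Thus bounded vectors of
$M_\eta$ come from bounded $h$. By \eqref{eq:perturbed} and
\eqref{eq:weak}, the projection onto $H$ of any weak limit of such vectors
is a multiple of $P_Hu$. Hence that limit lies in $M$.
\end{proof}

\section{Choosing the condition}\label{sec:choice}

\lead{We now aim the condition of Proposition~\ref{prop:condition} at a
given function. Its coefficients are real. Either this restriction can be
overcome by adding zeros, or it reflects a symmetry of the space, and
then half of the squared norm can still be removed.}

Dilate $\lambda$ by $p$ and multiply all functions by a suitable
character. These operations dilate and translate $S$, and they reduce us
to $p=1$ and $\theta=1$. Thus $H=PW_S(\Sigma)$ for a $1$-periodic set
$\Sigma\supset\Z$, and the available conditions are $\sum a_nF'(n)=0$
with $a_n$ real. The bounded operator
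\[
 J:H\to\ell^2(\Z),\qquad JF=(F'(n))_{n\in\Z},
\]
is nonzero by Proposition~\ref{prop:chain}(c). For $Y\subset\R$, let
$\mathcal R_Y$ be the closed real span of the vectors of $H(Y)$
representing the functionals $F'(n)$. Its orthogonal complement in $H(Y)$
for the inner product $\re\langle\cdot,\cdot\rangle$ is
\[
 \mathcal N_Y=\{F\in H(Y):\re JF=0\}.
\]

\subsection{A symmetry alternative}

\begin{lemma}\label{lem:alternative}
At least one of the following holds.
\begin{enumerate}
\item[(i)] There is an antilinear involution $\Cc$ of $H$ such that
$|\Cc F|=|F|$ on $\R$ and $J\Cc F=\overline{JF}$.
\item[(ii)] For every finite-dimensional $V\subset H$ and $\varepsilon>0$,
there is a set $Y$ with integer period such that
$V\subset_\varepsilon H(Y)$ and $\mathcal N_Y+i\mathcal N_Y$ is not dense
in $H(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F^*(\lambda)=\overline{F(\bar\lambda)}$ and $H^*=PW_{-S}(\Sigma)$,
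and define $J$ on $H^*$ by the same formula. On fibers for an integer
period $L$, let $JF=(F'(n))_{0\leq n<L}$. Suppose $Y$ is $L$-periodic and
$\mathcal N_Y+i\mathcal N_Y$ is dense in $H(Y)$. Then the closure of
$JH(Y)$ is invariant under complex conjugation, so it equals the closure
of $JH^*(Y)$. By \eqref{eq:fiber},
\begin{equation}\label{eq:same-range}
 J\bigl(H_t(Y)\bigr)=J\bigl((H^*)_t(Y)\bigr)
\end{equation}
for almost every $t$.

Assume that (ii) fails for $V$ and $\varepsilon$. Apply
Lemma~\ref{lem:hole} with $d(\ker J)<\rho<d(H)$ and $L$ large. For a
non-null set of $y$, equality \eqref{eq:same-range} holds almost
everywhere for $Y$, and also for each set $Y_j$ obtained by omitting the
coset of $y_j$. There are finitely many types, so we can fix one $t$ for
which all these equalities hold. Write $E=H_t$ and $E'=(H^*)_t$. We can
choose $t$ with two further properties, shared by most fibers:
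\begin{itemize}
\item $E$ and $E'$ have dimension greater than $m$, and the kernel of $J$
on each has dimension less than $m$;
\item every pair of types of $H$ and $H^*$ that has positive measure for
the period $1$ appears among their summands.
\end{itemize}

For generic $y$, the $m$ evaluations are independent on $E$ and on $E'$,
and $J$ is injective on $E(Y_j)$ and $E'(Y_j)$. So there is a unique
bijection $\Phi_j:E(Y_j)\to E'(Y_j)$ with $J\Phi_j=J$. It does not depend
on $y_j$, and it maps $E(Y)$ into $E'(Y)$. Therefore each function
\[
 F_1\,\Phi_jF_2-F_2\,\Phi_jF_1,\qquad F_1,F_2\in E(Y_j),
\]
vanishes at $y_j$. Outside a null set of $y$, this forces these entire
functions to vanish identically. Then $\Phi_j$ is multiplication by a
meromorphic function. All the $\Phi_j$ agree on $E(Y)\neq0$, so this
function $\varphi$ is the same for every $j$. The spaces $E(Y_j)$ span
$E$, and the $E'(Y_j)$ span $E'$. Hence
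\[
 \varphi E=E',\qquad J(\varphi F)=JF\quad(F\in E).
\]

Both $E$ and $E'$ are invariant under integer translations. At each
integer some member of $E$ has a simple zero, so $\varphi=1$ on $\Z$.
Multiplication by $\varphi(\lambda+1)/\varphi(\lambda)$ preserves $E$ and
has an eigenvector, so this quotient is constant. Thus $\varphi$ is
$1$-periodic, and it maps each summand of $E$ for the period $1$ onto the
corresponding summand of $E'$. All pairs of types appear, so for the
period $1$ we have $\varphi H_t=(H^*)_t$ for almost every $t$.

Applying the operation $*$ shows that $\varphi^*\varphi$ preserves almost
every $H_t$. It is therefore constant, equal to $1$. Hence $|\varphi|=1$
on $\R$ and $\varphi H=H^*$. The map $\Cc F=(\varphi F)^*$ satisfies (i).
\end{proof}

\subsection{Removing a fixed proportion}

\begin{proposition}\label{prop:choice}
Let $A\subset\R$ be finite, $V=H\ominus H(A)$, and $\varepsilon>0$. For
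every unit vector $f\in H(A)$ there are $Y\subset\R$ and a unit vector
$u\in\mathcal R_Y$ such that
\[
 V\subset_\varepsilon H(Y)\ominus\C u,\qquad|\langle f,u\rangle|>\tfrac23.
\]
\end{proposition}

\begin{proof}
In both cases of Lemma~\ref{lem:alternative} we choose a unit vector
$f_1\in H(A)$ with $|\langle f,f_1\rangle|\geq2^{-1/2}$. For arbitrarily
small $\delta<\varepsilon$ we then find $Y$ and a subspace $D_1\subset H(Y)$
with
\begin{equation}\label{eq:near}
 V+\C f_1\subset_\delta H(Y)\ominus D_1.
\end{equation}
Let $V_1$ be the projection of $V$ onto $H(Y)$. Let $u$ be the normalized
projection of $f_1$ onto $H(Y)\ominus(D_1+V_1)$. Since $f_1\perp V$,
\eqref{eq:near} gives $u\to f_1$ as $\delta\to0$. Since $u\perp V_1$, both
displayed conclusions hold for small $\delta$. It remains to make the
choices so that $u\in\mathcal R_Y$.

In case (ii), take $f_1=f$. Choose a periodic set $Y'$ such that $H(Y')$
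almost contains $V+\C f$, and such that the closure $D$ of
$\mathcal N_{Y'}+i\mathcal N_{Y'}$ is a proper subspace of $H(Y')$. Apply
Lemma~\ref{lem:kill} to $D\subsetneq H(Y')$ and to the projection of
$V+\C f$, obtaining a set $Y''$. Then \eqref{eq:near} holds with
$Y=Y'\cup Y''$ and $D_1=D(Y'')$. As $\mathcal N_Y\subset D_1$, we have
$u\in\mathcal R_Y$.

In case (i), the involution $\Cc$ is an isometry and preserves real
zeros. Write $f=f'+if''$, where $f',f''\in H(A)$ are fixed by $\Cc$. Their
inner product is real and $\|f'\|^2+\|f''\|^2=1$. Normalizing the longer
of the two gives $f_1$. Apply Lemma~\ref{lem:kill} with $D=\ker J$, and
put $D_1=D(Y)$. The spaces $H(Y)$, $D_1$, $V$ and $V_1$ are invariant
under $\Cc$, so $\Cc u=u$. If $F\in\mathcal N_Y$, then $F+\Cc F\in D_1$,
and
\[
 2\re\langle F,u\rangle=\langle F+\Cc F,u\rangle=0.
\]
Thus $u\in\mathcal R_Y$.
\end{proof}

\section{Construction of the frequency set}\label{sec:final}

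\lead{We alternate two kinds of finite batches. One gives completeness in
the closed union of the chain, and the other in its orthogonal
complement. Neither reduces much the distances that express minimality.}

Let $\Hh$ be the closure of $\bigcup_iG_i$. For finite $A\subset\R$ put
\[
 V_A=\spanop\{k^\Hh_\lambda:\lambda\in A\}=\Hh\ominus\Hh(A).
\]
Call $A$ \emph{independent} if these kernels are linearly independent.

\begin{lemma}\label{lem:inside}
Let $A$ be independent, $f\in\Hh(A)$ and $\varepsilon>0$. There is a
finite independent set $\Gamma$ such that
\[
 V_A\subset_\varepsilon\Hh(\Gamma),\qquad
 \dist(f,\Hh(\Gamma))\geq\tfrac12\|f\|.
\]
\end{lemma}

\begin{proof}
Let $\Aa$ be the closure of the family of spaces $\Hh(\Gamma)$ with
$\Gamma$ finite. If $M_n\to M$ and $\lambda$ is not a common zero of $M$,
then $k_\lambda^{M_n}\to k_\lambda^M\neq0$, so
$M_n(\{\lambda\})\to M(\{\lambda\})$. By induction and a decreasing limit,
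$M\in\Aa$ implies $M(Y)\in\Aa$ for every $Y\subset\R$. In particular all
the spaces $G_i(\Gamma)=\Hh(\Sigma_i\cup\Gamma)$ belong to $\Aa$, and so
do the spaces of Proposition~\ref{prop:condition}. Imposing zeros on $Y$
and passing to a limit in the coefficients, we obtain
\[
 H_i(Y)\ominus\C u\in\Aa\qquad(0\neq u\in\mathcal R_Y).
\]

We may assume $\|f\|=1$. Since $H_i\to\Hh$ and $A$ is independent,
$H_i\ominus H_i(A)\to V_A$ and $H_i(A)\to\Hh(A)$. For large $i$, apply
Proposition~\ref{prop:choice} to the normalized projection of $f$ onto
$H_i(A)$. It gives $M\in\Aa$ with $V_A\subset_{\varepsilon/2}M$ and
$\dist(f,M)>1/2$. Approximate $M$ by $\Hh(\Gamma)$ with $\Gamma$ finite,
and pass to an independent subset of $\Gamma$ with the same span.
\end{proof}

\begin{lemma}\label{lem:outside}
Let $A$ be finite, $g\in PW_S\ominus\Hh$ and $\varepsilon>0$. There is a
finite independent set $\Gamma$ such that
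$V_A\subset_\varepsilon\Hh(\Gamma)$ and $g$ is within $\varepsilon$ of the
span of the kernels of $PW_S$ at the points of $\Gamma$.
\end{lemma}

\begin{proof}
Choose $i$ with $V_A\subset_\varepsilon G_i$. Since $g\perp G_i$, it lies
in the closed span of the kernels of $PW_S$ at $\Sigma_i$. Take a finite
$\Gamma\subset\Sigma_i$ that gives the approximation. Then
$G_i\subset\Hh(\Gamma)$.

To prove independence, use Proposition~\ref{prop:chain}(a) to choose $j$
such that no point of $\Gamma$ is a common zero of $G_j$. Suppose
$\sum_{\lambda\in\Gamma}c_\lambda F(\lambda)=0$ for all $F\in G_j$. For
every function $\phi$ in a type of $G_j$ of positive measure,
\eqref{eq:fiber} gives
\[
 \sum_{\lambda\in\Gamma}c_\lambda\phi(\lambda)e(t\lambda)=0
\]
on a set of $t$ of positive measure. Hence $c_\lambda\phi(\lambda)=0$ for
each $\lambda$. Some such $\phi$ is nonzero at $\lambda$, so $c_\lambda=0$.
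\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose dense sequences $(f_n)$ in $\Hh$ and $(g_n)$ in $PW_S\ominus\Hh$,
with every term repeated infinitely often. Start with $A_0=\emptyset$ and
put $A_s=A_{s-1}\cup\Gamma_s$. For $s=2n-1$, take $\Gamma_s$ from
Lemma~\ref{lem:inside}, applied to the projection of $f_n$ onto
$\Hh(A_{s-1})$. For $s=2n$, take it from Lemma~\ref{lem:outside}, applied
to $g_n$. In both cases use $\varepsilon=2^{-s}$, so that
\begin{equation}\label{eq:angle}
 \dist(v,V_{\Gamma_s})^2\geq(1-4^{-s})\|v\|^2\qquad(v\in V_{A_{s-1}}).
\end{equation}
In particular each $A_s$ is independent. Let $\Lambda=\bigcup_sA_s$.

Suppose $F\in PW_S$ vanishes on $\Lambda$. The even steps give
$F\perp g_n$ for every $n$, so $F\in\Hh$. Step $2n-1$ multiplies
$\dist(f_n,V_{A_{2n-2}})^2$ by at most $3/4$. Every $f_n$ is treated
infinitely often, so the spaces $V_{A_s}$ have dense union in $\Hh$. Thus
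$F=0$, which proves completeness.

Let $\lambda\in A_r$, and let $d_s$ be the distance from $k^\Hh_\lambda$
to $V_{A_s\setminus\{\lambda\}}$. We have $d_r>0$, and \eqref{eq:angle}
gives
\[
 d_s^2\geq d_r^2\prod_{j>r}(1-4^{-j})>0\qquad(s\geq r).
\]
So some $F_\lambda\in\Hh\subset PW_S$ vanishes on
$\Lambda\setminus\{\lambda\}$ but not at $\lambda$. This proves
minimality. Finally, $F_\lambda$ is a nonzero entire function, and
therefore $\Lambda$ is locally finite.
\end{proof}

\begin{remark}[Scope of the construction]
The proof gives no uniform bound on the biorthogonal functions and no
separation of the frequencies. Boundedness of $S$ supplies the finiteness
of the set of types and the Taylor expansion \eqref{eq:taylor}. For an
unbounded set of finite measure, the functions of $PW_S$ need not be
differentiable, so Section~\ref{sec:condition} would require a different
argument.
\end{remark}

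\end{document}
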